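\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}
\usepackage[left=3.2cm,right=3.2cm,top=3.5cm,bottom=3.5cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vz}{\mathbf z}
\newcommand{\vb}{\mathbf b}
\newcommand{\vm}{\mathbf m}
\newcommand{\vf}{\mathbf f}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\D}{\mathrm d}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\T}{\mathbb T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\lt}{\mathfrak t}

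\begin{document}

\title[Global smooth compressible flows with transport noise]{Global smooth solutions to the compressible Navier--Stokes system with transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional barotropic Navier--Stokes system perturbed by a Stratonovich transport noise that conserves mass, momentum and energy. We show that a fixed family of 36 Fourier modes prevents the formation of singularities. For smooth data of any size and without vacuum, the unique strong solution is global with probability arbitrarily close to one, provided the noise intensity is large enough. The pressure is any smooth function with positive derivative, and the bulk viscosity is less than $23/3$ times the shear viscosity. Without noise, smooth data can implode in finite time. The main difficulty is that the density does not diffuse, so the noise makes it rougher. We resolve this by a Schauder estimate that needs no regularity of the density, together with a Lyapunov functional that measures the mixing of all functions of the density at once.
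\end{abstract}

\maketitle

\section{Introduction}

This paper deals with global regularity for the \emph{compressible Navier--Stokes system} perturbed by a noise of transport type,
\begin{gather}
\D\vr+\Div(\vr\vu)\dt+\sqrt\kappa\sum_j\sigma_j\cdot\nabla\vr\circ\D W_j=0,\label{E1}\\
\D(\vr\vu)+\big[\Div(\vr\vu\otimes\vu)+\nabla p(\vr)\big]\dt
+\sqrt\kappa\sum_j\sigma_j\cdot\nabla(\vr\vu)\circ\D W_j=\Div\mathbb S(\nabla\vu)\dt,\label{E2}\\
\mathbb S(\nabla\vu)=\mu\Big(\nabla\vu+\nabla^t\vu-\frac23\Div\vu\,\mathbb I\Big)+\lambda\Div\vu\,\mathbb I,\qquad\mu>0,\ \lambda\ge0,\label{E3}
\end{gather}
on the torus $\T=(\R/2\pi\mathbb Z)^3$. Here $\vr$ is the density, $\vu$ the velocity and $p$ the pressure. The $W_j$ are independent Wiener processes, the $\sigma_j$ are smooth solenoidal vector fields, and $\kappa>0$ is the intensity of the noise. The noise models advection by unresolved turbulent motion. It only rearranges the values of $\vr$ and $\vu$, so the deterministic energy balance holds for every realization. Weak solutions of this model were studied by Breit--Feireisl--Hofmanov\'a--Zatorska \cite{BFHZ} and Breit--Feireisl--Hofmanov\'a--Mucha \cite{BFHM}.

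For large data, the theory of compressible viscous fluids offers global weak solutions, due to Lions \cite{Li} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}, and unique smooth solutions on a short time interval. The same is true under stochastic forcing \cite{BFHbook}. Breit--Feireisl--Hofmanov\'a \cite{BFH} constructed a Markov selection as a substitute for uniqueness, and named the global existence of unique solutions as the gap in the theory. Without noise, global smooth solutions are known under smallness conditions \cite{MN,HLX}, and they do not exist in general. Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} and Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} constructed solutions whose density becomes infinite in finite time. Cao-Labora--G\'omez-Serrano--Shi--Staffilani \cite{CGSS} did so on $\T$.

One may therefore ask whether noise can close this gap. Noise with superlinear coefficients can prevent blow-up, see Crisan--Lang \cite{CL}, but it changes the energy balance. A conservative mechanism is enhanced dissipation by mixing \cite{CKRZ}, which Kiselev--Xu \cite{KX} used to suppress chemotactic explosion. Flandoli--Luo \cite{FL} showed that transport noise in the vorticity equation gives global regularity with high probability for incompressible fluids. Flandoli--Galeati--Luo \cite{FGL} treated a class of semilinear parabolic equations, and Agresti \cite{Ag} the incompressible equations in velocity form with a small hyperviscosity. These arguments use that every unknown diffuses. To our knowledge, no such result was known for compressible flow.

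\medskip

We prove that transport noise regularizes the system \eqref{E1}--\eqref{E3}. Let $p'>0$ and $\lambda<\frac{23}3\mu$, which includes the Stokes hypothesis $\lambda=0$. We fix 36 explicit fields $\sigma_j$. Then every smooth initial state without vacuum generates a global smooth solution with probability at least $1-\kappa^{-n}$, for any given $n$ and all large $\kappa$. The threshold for $\kappa$ depends on the state only through the upper and lower bounds of the density and the $L^q$-norm of the velocity, for some $q>3$.

The obstacle is the density. The noise stretches its level sets at rate $\kappa$, while its amplitude relaxes only at a rate of order one. Hence no modulus of continuity of $\vr$ is available uniformly in $\kappa$, although $\vr$ is a leading coefficient of the momentum equation. Moreover, the usual estimate of the gradient of the acceleration \cite{Ho} produces, for white noise, an It\^o correction that contains $\nabla\vr$.

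Our proof rests on two estimates, neither of which involves derivatives of the density. Both concern the effective velocity $\vw$, which is $\vu$ minus the velocity that balances the pressure. Its divergence is, up to a constant factor, the effective viscous flux of \cite{Ho,Li}; see also \cite{Ha}.

The first estimate is a pathwise bound for $\vw$ in $C^{1,\alpha}$, polynomial in $\kappa$. It exploits that a transported density is almost independent of time, in the weak sense, on small parabolic cylinders. We obtain it by the compactness method of Avellaneda--Lin \cite{AL} and Caffarelli \cite{Caf}.

The second estimate shows that $\vw$ decays in $L^2$ at a rate proportional to $\kappa$. Mixing of the pressure alone does not give a closed inequality, because its evolution involves further nonlinear functions of $\vr$. We therefore estimate the mixing of the Dirac mass $\delta_\vr$, regarded as a Hilbert space valued scalar. Equations for this object go back to the study of density oscillations by Serre \cite{Se}; see also \cite{Tz}. Together, the two estimates make the effective viscous flux small in $L^1(0,\infty;L^\infty)$, and this confines the density for all times.

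\medskip

Section \ref{s:frame} contains the Schauder estimate, Theorem \ref{thm:schauder}, which is deterministic. In Section \ref{s:NS} we introduce the noise, prove its mixing property and discuss local strong solutions. The main result, Theorem \ref{thm:main}, is stated and proved in Section \ref{s:main}.

\section{Analytical framework}\label{s:frame}

\subsection{Notation}
Integrals over $\T$ refer to the normalized Lebesgue measure. We write $\|\cdot\|_q$ for the norm of $L^q(\T)$ and $[\,\cdot\,]_\alpha$ for the spatial H\"older seminorm. Our conventions are $(\nabla\vu)_{km}=\partial_mu_k$ and $(\Div H)_k=\sum_i\partial_iH_{ki}$. The viscous term is
\[
\Div\mathbb S(\nabla\vu)=L\vu:=\mu\Delta\vu+\mu'\nabla\Div\vu,\qquad\mu'=\lambda+\mu/3 .
\]
Only the operator $L$ will matter, and we allow any $\mu'\ge0$. We set $\nu=\mu+\mu'$.

\subsection{Parabolic systems with a transported density}
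Fix $0<\underline\vr\le\overline\vr$ and $r\in(3,4)$, and let $\alpha=1-3/r\in(0,\frac14)$. We consider the linear system
\begin{equation}\label{lin}
\begin{gathered}
\partial_s\vr+\Div(\vr\vb)=0,\qquad\underline\vr\le\vr\le\overline\vr,\\
\vr(\partial_s\vz+\vb\cdot\nabla\vz)-L\vz=\Div H+\vf .
\end{gathered}
\end{equation}
All solutions are classical. The constants in this section depend only on $\underline\vr,\overline\vr,r,\mu,\mu'$.

\begin{Theorem}\label{thm:schauder}
There are $\delta>0$ and $C$ with the following property. Let $0<h\le1$, let \eqref{lin} hold on $[-h,0]\times\T$, and suppose that
\[
h^{\alpha/2}\|\vb\|_{L^\infty L^r}\le\delta,\qquad|H|\le|s/h|^{1/4}\big(\delta|\nabla\vz|+G\big)
\]
for some function $G\ge0$. Then
\begin{multline*}
\|\nabla\vz(0)\|_\infty+h^{\alpha/2}[\nabla\vz(0)]_\alpha\\
\le C\big(h^{-1+\alpha/2}\|\vz\|_{L^\infty L^r}+h^{\alpha/2}\|\vf\|_{L^\infty L^r}+h^{-1/8}\|G\|_{L^\infty L^{12}}\big).
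\end{multline*}
\end{Theorem}

The proof iterates the following lemma, where $Q_R=(-R^2,0]\times B_R$.

\begin{Lemma}\label{lem:step}
There are $\vartheta\in(0,\frac12)$, $\delta_0>0$ and $C_0$ with the following property. Let \eqref{lin} hold in $Q_1$, and suppose that
\begin{gather*}
\|\vz\|_{L^2(Q_1)}\le1,\qquad|H|\le\delta_0|\nabla\vz|+H_0,\\
\|\vb\|_{L^\infty(-1,0;L^r(B_1))}+\|\vf\|_{L^2(Q_1)}+\|H_0\|_{L^2(Q_1)}\le\delta_0 .
\end{gather*}
Then $\|\vz(0)\|_{L^2(B_{1/2})}\le C_0$, and there is an affine function $\ell=\ell(y)$ with
\[
|\nabla\ell|\le C_0,\qquad\|\vz-\ell\|_{L^2(Q_\vartheta)}\le\vartheta^{7/2+\alpha}.
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: Local energy estimate.} Test \eqref{lin} with $\varphi^2\vz$, where $\varphi$ is a parabolic cut-off function. By the continuity equation, the drift contributes only $\int\vr|\vz|^2\varphi\,\vb\cdot\nabla\varphi$. This is bounded by $C\|\vb\|_{L^3(B_1)}\|\varphi\vz\|_{L^6(B_1)}\|\vz\|_{L^2(B_1)}$. For small $\delta_0$, the Sobolev and Young inequalities give
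\begin{equation}\label{cacc}
\sup_{-9/16\le s\le0}\int_{B_{3/4}}|\vz|^2+\int_{Q_{3/4}}|\nabla\vz|^2\le C .
\end{equation}
This proves the first assertion.

\emph{Step 2: Densities independent of time.} Let $\vz$ satisfy \eqref{cacc} and solve
\begin{equation}\label{limit}
\partial_s(\vr_\infty\vz)=L\vz\quad\text{weakly in }Q_{3/4},
\end{equation}
where $\vr_\infty=\vr_\infty(y)\in[\underline\vr,\overline\vr]$ is measurable. Mollify in time and test with $\varphi^2\partial_s\vz$. This bounds $\partial_s\vz$ in $L^2L^2$ and $\vz$ in $L^\infty H^1$ on smaller cylinders. Since $\partial_s\vz$ solves the same equation, we can repeat the energy estimate and this argument. Thus $\vz$, $\partial_s\vz$ and $\partial_s^2\vz$ are bounded in $L^\infty H^1\subset L^\infty L^6$ on $Q_{5/8}$.

Now $L\vz=\vr_\infty\partial_s\vz$ and $L\partial_s\vz=\vr_\infty\partial_s^2\vz$. Interior elliptic regularity bounds $\vz$ and $\partial_s\vz$ in $L^\infty W^{2,6}\subset L^\infty C^{1,1/2}$ on $Q_{1/2}$. Let $\ell$ be the first order Taylor polynomial of $\vz(0,\cdot)$ at the origin. Then $|\nabla\ell|\le C_0$ and $\|\vz-\ell\|_{L^2(Q_\vartheta)}\le C\vartheta^4$. We fix $\vartheta$ so that $C\vartheta^4\le\frac12\vartheta^{7/2+\alpha}$.

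\emph{Step 3: Compactness.} Suppose that the second assertion fails for a sequence of solutions $(\vr_k,\vb_k,\vz_k)$ with $\delta_0=1/k$. We work on $Q_{3/4}$ and pass to subsequences. By \eqref{cacc}, $\vz_k\rightharpoonup\vz$ in $L^2H^1$, and $H_k$, $\vf_k$ and $\vr_k\vz_k\otimes\vb_k$ tend to zero in $L^2L^2$. The continuity equation shows that $\vr_k$ converges weakly-$*$ in $L^\infty$, and strongly in $L^2H^{-1}$, to a function $\vr_\infty$ independent of time. Hence $\vr_k\vz_k\rightharpoonup\vr_\infty\vz$, and $\vz$ solves \eqref{limit}.

The derivatives $\partial_s(\vr_k\vz_k)$ are bounded in $L^2H^{-1}$. By the Aubin--Lions lemma, $\vr_k\vz_k\to\vr_\infty\vz$ strongly in $L^2H^{-1}$. For $\varphi\in C_c^\infty(B_{3/4})$ it follows that
\[
\iint\varphi\,\vr_k|\vz_k-\vz|^2=\iint\varphi\big(\vr_k\vz_k\cdot\vz_k-2\vr_k\vz_k\cdot\vz+\vr_k|\vz|^2\big)\to0 .
\]
Thus $\vz_k\to\vz$ in $L^2(Q_{1/2})$. The function $\ell$ from Step 2 then satisfies the assertion for large $k$, a contradiction.
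\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schauder}]
Replacing $\vz$ by $h^{-1/2}\vz(hs,x_0+h^{1/2}y)$, with $x_0$ arbitrary, reduces the problem to $Q_1$ and produces the stated powers of $h$. After dividing $\vz,H,\vf,G$ by a constant, we may assume that on $Q_1$
\[
\|\vz\|_{L^2}\le1,\qquad\|\vb\|_{L^\infty L^r}+\|\vf\|_{L^\infty L^r}+\|G\|_{L^\infty L^{12}}\le C\delta .
\]
Let $R_k=\vartheta^k$ and $\ell_0=0$. We construct affine functions $\ell_k$ with $|\nabla\ell_k|\le C_0\sum_{i<k}R_i^\alpha$ such that
\[
\vz_k(s,y)=R_k^{-1-\alpha}(\vz-\ell_k)(R_k^2s,R_ky)\quad\text{satisfies}\quad\|\vz_k\|_{L^2(Q_1)}\le1 .
\]
Given $\ell_k$, the function $\vz_k$ solves \eqref{lin} with the rescaled density and with
\[
\vb_k=R_k\vb,\qquad\vf_k=R_k^{1-\alpha}(\vf-\vr\,\vb\cdot\nabla\ell_k),\qquad H_k=R_k^{-\alpha}H,
\]
the right-hand sides being evaluated at $(R_k^2s,R_ky)$. Since $\alpha=1-3/r$, the norms of $\vb_k$ and $\vf_k$ in $L^\infty L^r$ are at most $C\delta$. Moreover,
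\[
|H_k|\le\delta|\nabla\vz_k|+R_k^{1/2-\alpha}\big(\delta|\nabla\ell_k|+G(R_k^2s,R_ky)\big).
\]
The last term has norm at most $C\delta R_k^{1/4-\alpha}\le C\delta$ in $L^2(Q_1)$. The constants do not depend on $k$. For small $\delta$, Lemma \ref{lem:step} therefore applies to $\vz_k$, and we set $\ell_{k+1}(y)=\ell_k(y)+R_k^{1+\alpha}\ell(y/R_k)$.

The lemma also gives $\|\vz(0)-\ell_k\|_{L^2(B_{R_k/2})}\le C_0R_k^{5/2+\alpha}$ for all $k$. Hence $\nabla\vz(0,0)=\lim\nabla\ell_k$ is bounded. As $x_0$ was arbitrary, Campanato's characterization of $C^{1,\alpha}$ \cite{Cam} yields the bound for the seminorm.
\end{proof}

\section{The compressible Navier--Stokes system}\label{s:NS}

From now on $p\in C^\infty(0,\infty)$ and $p'>0$. We fix a stochastic basis $(\Omega,\mathfrak F,(\mathfrak F_t)_{t\ge0},\mathcal P)$ with a complete right-continuous filtration, carrying independent Wiener processes $W_1,\dots,W_{36}$. The letter $N$ denotes continuous local martingales. We write $\D X\le a\dt+\D N$ if $X$ is an It\^o process whose drift is at most $a$.

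\subsection{Driving noise}
Let $\Lambda\subset\mathbb Z^3$ consist of the nine vectors $e_i$ and $e_i\pm e_j$, $i<j$. For $l\in\Lambda$ choose an orthonormal basis $a_{l,1},a_{l,2}$ of $l^\perp$. The fields $\sigma_1,\dots,\sigma_{36}$ are
\begin{equation}\label{modes}
a_{l,i}\cos(l\cdot x),\quad a_{l,i}\sin(l\cdot x),\qquad l\in\Lambda,\ i=1,2 .
\end{equation}
We abbreviate $\xi_j=\sigma_j\cdot\nabla$.

For a function $\theta$ on $\T$ with values in a separable Hilbert space $\mathcal H$, let
\[
\|\theta\|_*^2=\sum_{k\ne0}\omega(k)\,|\hat\theta_k|_{\mathcal H}^2,\qquad\omega(k)=\frac1{K+|k|^2}.
\]
This is equivalent to the squared $H^{-1}$-norm of $\theta-\int\theta\dx$. Exponential mixing by transport noise is well known, see \cite{GY,CDG,LTZ}. We need it in the following differential form, and we use the Fourier method of \cite{LTZ}.

\begin{Lemma}\label{lem:mix}
There are absolute constants $K\ge1$ and $c_0>0$ such that every continuous adapted $C^2(\T;\mathcal H)$-valued solution of
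\[
\D\theta+\sqrt\kappa\sum_j\xi_j\theta\circ\D W_j=g\dt
\]
satisfies
\[
\D\|\theta\|_*^2\le\big(-c_0\kappa\|\theta\|_*^2+2\langle\theta,g\rangle_*\big)\dt+\D N .
\]
\end{Lemma}

\begin{proof}
By It\^o's formula, the noise contributes $\kappa\sum_j(\|\xi_j\theta\|_*^2+\langle\theta,\xi_j^2\theta\rangle_*)$ to the drift. Add the terms of each cosine and sine in \eqref{modes}, and use $a_{l,i}\cdot l=0$. The result is $\frac\kappa2\sum_{k\ne0}\Gamma(k)|\hat\theta_k|^2$, where
\[
\Gamma(k)=\sum_{l\in\Lambda}\Big(|k|^2-\frac{(k\cdot l)^2}{|l|^2}\Big)\big(\omega(k+l)+\omega(k-l)-2\omega(k)\big).
\]
The omission of the zero mode has no effect, as the first factor vanishes for $k=\pm l$. We have $\nabla^2\omega=-2\omega^2\mathbb I+8\omega^3k\otimes k$ and $|\nabla^4\omega|\le C\omega^3$, with $C$ independent of $K$. A direct computation gives
\[
\sum_{l\in\Lambda}|l|^2=15,\qquad\sum_{l\in\Lambda}(k\cdot l)^2=5|k|^2,\qquad\sum_{l\in\Lambda}\frac{(k\cdot l)^4}{|l|^2}=3|k|^4 .
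\]
Taylor's formula therefore yields
\[
\Gamma(k)\le-20|k|^2\omega^2+16|k|^4\omega^3+C|k|^2\omega^3\le\Big(-4+\frac CK\Big)|k|^2\omega^2 .
\]
For large $K$ and $|k|\ge1$ this is at most $-2\omega/(K+1)$.
\end{proof}

Let $\Phi_t$ be the flow of $\D\Phi_t=\sqrt\kappa\sum_j\sigma_j(\Phi_t)\circ\D W_j$ with $\Phi_0=\mathrm{id}$. It consists of smooth volume preserving diffeomorphisms, and all its spatial derivatives are continuous in time \cite[Chapter 4]{Ku}. We set $\Phi_{s,t}=\Phi_t\circ\Phi_s^{-1}$.

\begin{Lemma}\label{lem:flow}
Let $\eta\in(0,1)$, $n\ge1$ and $h_\kappa(t)=\kappa^{-1-\eta}(1+t)^{-\eta}$. For all large $\kappa$ there is an event $\Omega_1$, of probability at least $1-\frac12\kappa^{-n}$, on which
\[
\|\nabla\Phi_{s,t}-\mathbb I\|_\infty\le\kappa^{-\eta/8}\Big(\frac{t-s}{h_\kappa(t)}\Big)^{1/4}\qquad\text{whenever }0\le s\le t\le s+h_\kappa(t).
\]
\end{Lemma}

\begin{proof}
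For $i=0,1,\dots$ let $Z_i$ be the supremum of
\[
(\kappa(t-s))^{-1/4}\|\nabla\Phi_{s,t}-\mathbb I\|_\infty\quad\text{over}\quad i\le\kappa s<\kappa t\le i+2 .
\]
The law of $Z_i$ depends neither on $i$ nor on $\kappa$. For $\kappa=1$ and $s,t\le2$, the standard moment bounds for the flow give $\mathbb E\|\nabla\Phi_t-\nabla\Phi_s\|_{W^{1,k}}^k\le C_k|t-s|^{k/2}$ for all $k\ge2$. Since $\det\nabla\Phi_s=1$, we also have
\[
\|\nabla\Phi_{s,t}-\mathbb I\|_\infty\le C\|\nabla\Phi_t-\nabla\Phi_s\|_\infty\|\nabla\Phi_s\|_\infty^2 .
\]
The Sobolev embedding and Kolmogorov's criterion show that $Z_0$ has finite moments of all orders. By Chebyshev's inequality, the event
\[
\Omega_1=\big\{Z_i\le(\kappa(1+i))^{\eta/16}\text{ for all }i\big\}
\]
has the required probability. For $i=\lfloor\kappa s\rfloor$ it gives $Z_i\le(\kappa^2(1+t))^{\eta/16}$, and the claim follows.
\end{proof}

\subsection{Strong solutions}

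\begin{Definition}\label{def:sol}
Let $\vr_0>0$ and $\vu_0$ be smooth. A \emph{strong solution} consists of a stopping time $\lt>0$ and an adapted process $(\vr,\vu)$ on $[0,\lt)$ such that
\begin{enumerate}[(a)]
\item $(\vr,\vu)$ has continuous paths in $C^\infty(\T)$, and $\vr>0$;
\item $(\vr,\vu)(0)=(\vr_0,\vu_0)$, and \eqref{E1}--\eqref{E3} hold on $[0,\lt)$ at every $x\in\T$.
\end{enumerate}
It is \emph{maximal} if it extends every other strong solution with the same data.
\end{Definition}

The flow removes the stochastic integrals. Fix $t_*\ge0$. For a function $f(s,x)$ put $\tilde f(s)=f(s)\circ\Phi_{s,t_*}^{-1}$, and let
\[
A=\nabla\Phi_{s,t_*}\circ\Phi_{s,t_*}^{-1},\qquad\vb=A\tilde\vu .
\]
For $t_*=0$, the It\^o--Wentzell formula and Piola's identity show that \eqref{E1}--\eqref{E3} is equivalent to
\begin{equation}\label{frame}
\begin{gathered}
\partial_s\tilde\vr+\Div(\tilde\vr\vb)=0,\\
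\tilde\vr(\partial_s\tilde\vu+\vb\cdot\nabla\tilde\vu)=\Div\Big(\big[\mu\nabla\tilde\vu\,A+\big(\mu'\operatorname{tr}(\nabla\tilde\vu\,A)-p(\tilde\vr)\big)\mathbb I\big]A^t\Big).
\end{gathered}
\end{equation}
Other values of $t_*$ correspond to a time-independent change of variables, so \eqref{frame} holds pathwise for every $t_*$. Note that $\Div\vb=\widetilde{\Div\vu}$, and that $A=\mathbb I$ at $s=t_*$. In particular, integrals of the form $\int B(\vr,\vu)\dx$ obey the same balance laws as in the absence of noise.

Let $\mathcal R=\nu^{-1}\nabla\Delta^{-1}$, extended by zero on constants, and $\bar p(t)=\int p(\vr)\dx$. We define
\begin{equation}\label{eff}
\vv=\mathcal Rp(\vr),\qquad\vw=\vu-\vv,\qquad F=\nu\Div\vw=\nu\Div\vu-p(\vr)+\bar p .
\end{equation}
Then $L\vu-\nabla p(\vr)=L\vw$, and the continuity equation becomes
\begin{equation}\label{logrho}
\nu(\partial_s+\vb\cdot\nabla)\log\tilde\vr=-\big(p(\tilde\vr)-\bar p\big)-\tilde F .
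\end{equation}

\begin{Proposition}\label{prop:local}
There is a unique maximal strong solution. Let $\alpha\in(0,1)$. Almost surely on $\{\lt<\infty\}$,
\begin{equation}\label{crit}
\sup_{\lt/2\le t<\lt}\big(\|\log\vr(t)\|_\infty+\|\vw(t)\|_{C^{1,\alpha}}\big)=\infty .
\end{equation}
\end{Proposition}

\begin{proof}
We use \eqref{frame} with $t_*=0$. This is a transport equation coupled with a strongly parabolic system, whose coefficients are smooth in space and continuous in time. The classical local existence proof (linearization, energy estimates in $H^3$ and contraction in $L^2$, cf.\ \cite{MN}) needs no time derivatives of the coefficients. It gives a unique solution, which is adapted because the iterates are. The solution continues as long as $\|(\tilde\vr,\tilde\vu)\|_{H^3}+\|1/\tilde\vr\|_\infty$ stays bounded.

Suppose that the quantity in \eqref{crit} is bounded on a finite interval $[T_0,T)$. We show that all Sobolev norms stay bounded there. This proves \eqref{crit} as well as the persistence of smoothness. In this proof constants may depend on the path.

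Let $X=e+[\log\tilde\vr]_\alpha$. The logarithmic estimate for singular integrals gives $\|\nabla\vv\|_\infty\le C\log X$, hence $\|\nabla\vb\|_\infty\le C\log X$. From \eqref{logrho} we obtain
\[
X(t)\le X(T_0)+C\int_{T_0}^tX\log X\,\D s .
\]
So $X$ and $\|\tilde\vu\|_{W^{1,\infty}}$ are bounded. By \eqref{logrho}, $\tilde\vr$ is then uniformly continuous in space and time. The $W^{2,1}_6$-estimate for parabolic systems with uniformly continuous leading coefficients \cite{So} and the differentiated continuity equation give
\[
\int_{T_0}^t\|\tilde\vu\|_{W^{2,6}}^6\,\D s\le C+C\int_{T_0}^t\|\nabla\tilde\vr\|_6^6\,\D s,\qquad
\frac{\D}{\D t}\|\nabla\tilde\vr\|_6\le C\big(\|\nabla\tilde\vr\|_6+\|\tilde\vu\|_{W^{2,6}}\big).
\]
By Gronwall's lemma, $\tilde\vr\in L^\infty W^{1,6}$ and $\tilde\vu\in L^6W^{2,6}$.

Finally, let $k\ge2$. For a leading coefficient $a$ of $\tilde\vr^{-1}$ times the viscous operator, we have the commutator estimate
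\[
\|[\nabla^{k-1},a]\nabla^2\tilde\vu\|_2\le C\big(\|a\|_{W^{1,6}}\|\tilde\vu\|_{W^{k,3}}+\|a\|_{W^{k-1,6}}\|\tilde\vu\|_{W^{2,3}}\big).
\]
Together with the G\aa rding and Moser inequalities, it yields
\begin{align*}
\frac{\D}{\D t}\|\tilde\vr\|_{H^k}&\le C\big(\|\tilde\vr\|_{H^k}+\|\tilde\vu\|_{H^{k+1}}\big),\\
\frac{\D}{\D t}\|\tilde\vu\|_{H^k}^2+c\|\tilde\vu\|_{H^{k+1}}^2&\le C\|\tilde\vu\|_{H^k}^2+C\big(1+\|\tilde\vu\|_{W^{2,6}}^2\big)\big(1+\|\tilde\vr\|_{H^k}^2\big).
\end{align*}
Another application of Gronwall's lemma completes the proof.
\end{proof}

\section{Main result \& proof}\label{s:main}

\begin{Theorem}\label{thm:main}
Let $p\in C^\infty(0,\infty)$ with $p'>0$, let $0\le\mu'<8\mu$, and let the noise be given by \eqref{modes}. For all $q>3$, $M\ge1$ and $n\ge1$ there are positive constants $\kappa_0$, $C$, $c$ with the following property. Let $\kappa\ge\kappa_0$, and let $(\vr_0,\vu_0)$ be smooth with
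\[
M^{-1}\le\vr_0\le M,\qquad\|\vu_0\|_q\le M .
\]
Then, with probability at least $1-\kappa^{-n}$, the maximal strong solution of \eqref{E1}--\eqref{E3} is global and satisfies, for all $t\ge0$,
\[
\frac1{2M}\le\vr(t)\le2M,\qquad\Big\|\vr(t)-\int\vr_0\dx\Big\|_\infty\le Ce^{-ct},\qquad\|\vu(t)-\mathbf V\|_2\le\kappa^{n+1}e^{-c\kappa t},
\]
where $\mathbf V=\int\vr_0\vu_0\dx\big/\int\vr_0\dx$.
\end{Theorem}

\begin{Remark}
\begin{enumerate}[(a)]
\item For the stress \eqref{E3}, the condition $\mu'<8\mu$ means $\lambda<\frac{23}3\mu$. It is the condition under which Sun--Wang--Zhang \cite{SWZ} proved that a deterministic solution with bounded density stays smooth. We use it only in Lemma \ref{lem:Lq}, and we do not know whether it can be removed.
\item The theorem applies to $p=a\vr^\gamma$ for every $\gamma>0$, and to $L=\mu\Delta$. In particular, it applies to the periodic data of \cite{CGSS}, which implode when $\kappa=0$.
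\item We do not claim that solutions are global with probability one for a fixed $\kappa$.
\end{enumerate}
\end{Remark}

We begin with two reductions. First, we may assume $\mathbf V=0$. Indeed, pass to $\vr(t,x+\mathbf Vt)$ and $\vu(t,x+\mathbf Vt)-\mathbf V$. This rotates each pair of a cosine and a sine in \eqref{modes} by the deterministic angle $l\cdot\mathbf Vt$, which is absorbed by passing to new Wiener processes. The bound for $\|\vu_0\|_q$ changes only by an amount depending on $M$. Thus the momentum $\vm=\vr\vu$ has mean zero for all times.

Second, since $\mu'<8\mu$, we may decrease $q$ so that
\begin{equation}\label{q}
3<q\le4,\qquad4\mu(q-1)>\mu'(q-2)^2 .
\end{equation}
We then fix
\[
r=\frac{3+q}2,\qquad\alpha=1-\frac3r,\qquad\eta=\frac\alpha8 .
\]

Let $\tau\le\lt$ be the first time at which $\min\vr\le(2M)^{-1}$ or $\max\vr\ge2M$, with $\tau=\lt$ if there is no such time. All estimates below are made on $[0,\tau)$. Their constants are deterministic and depend only on $p,\mu,\mu',q,M,n$. In particular, they do not depend on $\kappa$, which is taken large. By the Calder\'on--Zygmund theorem,
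\begin{equation}\label{vbound}
\|\vv\|_\infty+\|\nabla\vv\|_k\le C_k\qquad\text{for all }k<\infty .
\end{equation}

Theorem \ref{thm:main} will follow from the decay of $\vw$ (Proposition \ref{prop:decay}) and its regularity (Proposition \ref{prop:reg}). Both use a subcritical bound for the velocity.

\subsection{Integrability of the velocity}
The following estimate is classical without noise, cf.\ \cite{Ho,SWZ}.

\begin{Lemma}\label{lem:Lq}
Almost surely, $\|\vu(t)\|_q\le C$ for all $t<\tau$.
\end{Lemma}

\begin{proof}
As noted after \eqref{frame}, the deterministic balance laws hold. The energy balance gives $\|\vu\|_2\le C$. Next,
\begin{align*}
-\int L\vu\cdot|\vu|^{q-2}\vu\dx&\ge\int|\vu|^{q-2}\Big(\mu|\nabla\vu|^2+\Big[\mu(q-2)-\frac{\mu'}4(q-2)^2\Big]\big|\nabla|\vu|\big|^2\Big)\dx\\
&\ge c\int|\vu|^{q-2}|\nabla\vu|^2\dx ,
\end{align*}
by Young's inequality, \eqref{q} and $|\nabla|\vu||\le|\nabla\vu|$. Since the pressure is bounded and $q-2\le2$,
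\[
\frac{\D}{\D t}\int\vr|\vu|^q\dx+c\int|\vu|^{q-2}|\nabla\vu|^2\dx\le C\int|\vu|^{q-2}\dx\le C .
\]
Poincar\'e's inequality for $|\vu|^{q/2}$ and the bound for $\|\vu\|_2$ show that $y=\int\vr|\vu|^q\dx$ satisfies $y'+cy\le C$.
\end{proof}

\subsection{Enhanced dissipation}

\begin{Proposition}\label{prop:decay}
There is an event $\Omega_2$, of probability at least $1-\frac12\kappa^{-n}$, on which
\[
\|\vu(t)\|_2+\|\vw(t)\|_2\le\kappa^{n+1}e^{-c\kappa t}\qquad\text{for all }t<\tau .
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: Mixing of the density.} Let $\mathcal H=H^{-4}(\R)$ and $\Theta(t,x)=\delta_{\vr(t,x)}\in\mathcal H$. The map $\zeta\mapsto\delta_\zeta$ is of class $C^3$ with values in $\mathcal H$, so the chain rule applies to $\Theta$. For $\phi\in H^4(\R)$ we have $\phi(\vr)=\langle\Theta,\phi\rangle$, and hence
\begin{equation}\label{allg}
\|\phi(\vr)\|_*\le\|\phi\|_{H^4}\|\Theta\|_* .
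\end{equation}
Let $\chi\in C_c^\infty(0,\infty)$ equal one on $[(2M)^{-1},2M]$. Using \eqref{allg} with $\phi=\chi p$, we get
\begin{equation}\label{uv}
\|p(\vr)\|_*+\|\vv\|_2\le C\|\Theta\|_*,\qquad\|\vu\|_2\le\|\vw\|_2+C\|\Theta\|_* .
\end{equation}

By \eqref{E1} and \eqref{eff},
\begin{multline}\label{renorm}
\D\phi(\vr)+\sqrt\kappa\sum_j\xi_j\phi(\vr)\circ\D W_j\\
=\Big[-\Div(\phi(\vr)\vu)+\frac1\nu\big(\phi(\vr)-\vr\phi'(\vr)\big)\big(p(\vr)-\bar p+F\big)\Big]\dt .
\end{multline}
So $\Theta$ satisfies the equation of Lemma \ref{lem:mix} with
\[
g=-\Div(\Theta\vu)+\mathcal A_t^*\Theta+F\,\Xi .
\]
Here $\Xi$, defined by $\langle\Xi,\phi\rangle=\nu^{-1}(\phi(\vr)-\vr\phi'(\vr))$, is bounded in $\mathcal H$, and $\mathcal A_t^*$ is the transpose of
\[
\mathcal A_t\phi(\zeta)=\nu^{-1}\chi(\zeta)\big(p(\zeta)-\bar p(t)\big)\big(\phi(\zeta)-\zeta\phi'(\zeta)\big).
\]
This is a first order differential operator in $\zeta$ with real, smooth, compactly supported coefficients, whose derivatives are bounded uniformly in time. The usual commutator estimate gives $\operatorname{Re}\langle\mathcal A_t^*\psi,\psi\rangle_{\mathcal H}\le C|\psi|_{\mathcal H}^2$ for $\psi\in H^{-3}(\R)$. The operator does not depend on $x$, so we may apply this to each Fourier coefficient of $\Theta$. Consequently,
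\[
\langle\Theta,g\rangle_*\le C\|\Theta\|_*\big(\|\vu\|_2+\|\Theta\|_*+\|\nabla\vw\|_2\big).
\]
By Lemma \ref{lem:mix} and \eqref{uv}, for large $\kappa$,
\begin{equation}\label{I1}
\D\|\Theta\|_*^2\le\Big(-\frac{c_0\kappa}2\|\Theta\|_*^2+\frac C\kappa\|\vw\|_{H^1}^2\Big)\dt+\D N .
\end{equation}

\emph{Step 2: Mixing of the momentum.} The momentum satisfies the equation of Lemma \ref{lem:mix} with $g=L\vw-\Div(\vm\otimes\vu)$. By Lemma \ref{lem:Lq}, \eqref{vbound} and \eqref{uv},
\[
\|\vm\otimes\vu\|_2\le C\big(\|\vu\|_3\|\vw\|_6+\|\vu\|_2\|\vv\|_\infty\big)\le C\big(\|\vw\|_{H^1}+\|\Theta\|_*\big).
\]
Therefore
\begin{equation}\label{I2}
\D\|\vm\|_*^2\le\Big(-\frac{c_0\kappa}2\|\vm\|_*^2+\frac C\kappa\big(\|\vw\|_{H^1}^2+\|\Theta\|_*^2\big)\Big)\dt+\D N .
\end{equation}

\emph{Step 3: Energy of the effective velocity.} Let $\pi=\vr p'(\vr)-p(\vr)$ and $\mathcal C_j=[\xi_j,\mathcal R]$. Apply $\mathcal R$ to \eqref{renorm} with $\phi=\chi p$ and subtract the result from the equation for $\vu$. We find
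\[
\D\vw+\sqrt\kappa\sum_j(\xi_j\vw+\mathcal C_jp)\circ\D W_j=\big(-\vu\cdot\nabla\vw+\vr^{-1}L\vw+\mathbf g\big)\dt,
\]
where
\[
\mathbf g=\mathcal R\big(\Div(p\vu)+\pi\Div\vu\big)-\vu\cdot\nabla\vv .
\]
The $\xi_j$ are skew-symmetric derivations, so
\[
\frac12\,\D\!\int\vr|\vw|^2\dx=\int\big(\vw\cdot L\vw+\vr\vw\cdot\mathbf g\big)\dx\dt-\sqrt\kappa\sum_j\Big(\int\vr\vw\cdot\mathcal C_jp\dx\Big)\circ\D W_j .
\]
Converting the last term to It\^o form adds the drift
\begin{equation}\label{ito}
\frac\kappa2\sum_j\int\Big(\vr|\mathcal C_jp|^2-\vr\vw\cdot[\xi_j,\mathcal C_j]p\Big)\dx ,
\end{equation}
in which no derivative falls on $\vr\vw$. The operator $\mathcal R$ is pseudodifferential of order $-1$, and commutation with a smooth vector field does not raise the order. Thus $\mathcal C_j$ and $[\xi_j,\mathcal C_j]$ map $H^{-1}$ to $L^2$. They also annihilate constants. By \eqref{uv}, the drift \eqref{ito} is at most $C\kappa\|\Theta\|_*(\|\Theta\|_*+\|\vw\|_2)$.

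To estimate $\mathbf g$, write $\nu\pi\Div\vu=\pi p-\bar p\,\pi+\pi F$ and use \eqref{allg} for the first two terms. This gives
\begin{align*}
\Big|\int\vr\vw\cdot\mathbf g\dx\Big|&\le C\|\vw\|_2\big(\|\vu\|_2+\|\Theta\|_*+\|\nabla\vw\|_2\big)+C\|\vw\|_6\|\vu\|_2\|\nabla\vv\|_3\\
&\le\frac\mu2\|\nabla\vw\|_2^2+C\big(\|\vw\|_2^2+\|\Theta\|_*^2\big).
\end{align*}
We conclude that
\begin{equation}\label{I3}
\D\!\int\vr|\vw|^2\dx\le\Big(-\mu\|\nabla\vw\|_2^2+C\|\vw\|_2^2+C\kappa\|\Theta\|_*\big(\|\Theta\|_*+\|\vw\|_2\big)\Big)\dt+\D N .
\end{equation}

\emph{Step 4: The Lyapunov functional.} Since $\vm$ has mean zero,
\[
\int\vr|\vw|^2\dx=\int\vm\cdot\vw\dx-\int\vr\vv\cdot\vw\dx\le C\|\vm\|_*\|\nabla\vw\|_2+C\|\Theta\|_*\|\vw\|_2 .
\]
Hence
\begin{equation}\label{I4}
\kappa\|\vw\|_2^2\le C\big(\|\nabla\vw\|_2^2+\kappa^2\|\vm\|_*^2+\kappa\|\Theta\|_*^2\big).
\end{equation}
Let $X=\int\vr|\vw|^2\dx+\varepsilon\kappa\|\vm\|_*^2$, where $\varepsilon$ is so small that $\varepsilon C\le\mu/2$ for the constant in \eqref{I2}. By \eqref{I2} and \eqref{I3}, the drift of $X$ is at most
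\[
-\frac\mu2\|\nabla\vw\|_2^2-\frac{\varepsilon c_0}2\kappa^2\|\vm\|_*^2+C\|\vw\|_2^2+C\kappa\|\Theta\|_*\big(\|\Theta\|_*+\|\vw\|_2\big).
\]
By \eqref{I4}, half of the first two terms is at most $-c\kappa\|\vw\|_2^2+C\kappa\|\Theta\|_*^2$. Young's inequality now gives, for large $\kappa$,
\[
\D X\le\Big(-\frac\mu4\|\nabla\vw\|_2^2-c\kappa X+C_1\kappa\|\Theta\|_*^2\Big)\dt+\D N .
\]
Set $Y=X+4C_1c_0^{-1}\|\Theta\|_*^2$. Adding \eqref{I1} and increasing $\kappa$ once more, we obtain
\[
\D Y\le-c_1\kappa Y\dt+\D N,\qquad Y(0)\le C\kappa ,
\]
with some $c_1>0$. Thus $e^{c_1\kappa t}Y(t)$ is a nonnegative local supermartingale on $[0,\tau)$. After localization, the maximal inequality yields
\[
\mathcal P\Big(\sup_{t<\tau}e^{c_1\kappa t}Y(t)>\kappa^{n+2}\Big)\le C\kappa^{-n-1}\le\tfrac12\kappa^{-n}.
\]
As $\|\vu\|_2^2+\|\vw\|_2^2\le CY$ by \eqref{uv}, the proposition follows.
\end{proof}

\subsection{Regularity of the effective velocity}
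Let $\Omega_1$ and $h_\kappa$ be as in Lemma \ref{lem:flow}, and put $h(t)=\min\{t/2,h_\kappa(t)\}$.

\begin{Proposition}\label{prop:reg}
On $\Omega_1$ we have, for $0<t<\tau$,
\[
\|\nabla\vw(t)\|_\infty\le Ch(t)^{-1+\alpha/2},\qquad[\nabla\vw(t)]_\alpha\le Ch(t)^{-1}.
\]
\end{Proposition}

\begin{proof}
Fix $t$, write $h=h(t)$, and consider \eqref{frame} with $t_*=t$ on the interval $[t-h,t]$. By Lemma \ref{lem:flow},
\[
|A-\mathbb I|\le\kappa^{-\eta/8}\big((t-s)/h\big)^{1/4}.
\]
In these coordinates we define $\vv_*=\mathcal Rp(\tilde\vr)$ and $\vz=\tilde\vu-\vv_*$. Then $\vz(t)=\vw(t)$, and $\vv_*$ satisfies \eqref{vbound}. The continuity equation gives
\[
\partial_s\vv_*=-\mathcal R\big(\Div(p(\tilde\vr)\vb)+\tilde\pi\Div\vb\big).
\]
Hence $(\tilde\vr,\vb,\vz)$ solves \eqref{lin} with
\[
\vf=\tilde\vr\,\mathcal R\big(\Div(p(\tilde\vr)\vb)+\tilde\pi\Div\vb\big)-\tilde\vr\,\vb\cdot\nabla\vv_* .
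\]
The term $H$ is the difference between the stress in \eqref{frame} and its value for $A=\mathbb I$, so that
\[
|H|\le C|A-\mathbb I|\big(|\nabla\vz|+|\nabla\vv_*|+1\big).
\]

The change of variables preserves volume, and $r<q$. Lemma \ref{lem:Lq} and \eqref{vbound} therefore give
\[
\|\vb\|_q+\|\vz\|_r+\|\nabla\vv_*\|_{12}\le C,\qquad\|\vf\|_r\le C\big(1+\|\Div\vu\|_\infty\big)\le C\big(1+\|\nabla\vw\|_\infty\big).
\]
Since $h\le\kappa^{-1}$, the hypotheses of Theorem \ref{thm:schauder} hold for large $\kappa$, with $G=C(|\nabla\vv_*|+1)$. Thus
\[
\|\nabla\vw(t)\|_\infty+h^{\alpha/2}[\nabla\vw(t)]_\alpha\le Ch^{-1+\alpha/2}+Ch^{\alpha/2}\sup_{t-h\le s\le t}\|\nabla\vw(s)\|_\infty .
\]
Let $U(t)$ be the left-hand side multiplied by $h(t)^{1-\alpha/2}$. As $h(s)\ge h(t)/2$ on $[t-h,t]$, we have
\[
U(t)\le C+C\kappa^{-\alpha/2}\sup_{0<s\le t}U(s).
\]
The supremum is finite because the solution is smooth on $[0,t]$. For large $\kappa$ it can be absorbed, and so $U\le2C$.
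\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work on $\Omega_1\cap\Omega_2$, which has probability at least $1-\kappa^{-n}$. We claim that
\begin{equation}\label{flux}
\int_0^\tau e^t\|F(t)\|_\infty\dt\le C\kappa^{-\alpha/4}.
\end{equation}
Let $t_1=\kappa^{-1+\eta}$. By Proposition \ref{prop:reg} and the choice $\eta=\alpha/8$,
\[
\int_0^{t_1\wedge\tau}\|F\|_\infty\dt\le Ct_1^{\alpha/2}+Ct_1\kappa^{(1+\eta)(1-\alpha/2)}\le C\kappa^{-\alpha/4}.
\]
For $t\ge t_1$ we have $h(t)^{-1}\le\kappa^2(1+t)$. Mollifying $F=\nu\Div\vw$ at a scale $\epsilon\le1$ gives
\[
\|F\|_\infty\le C\epsilon^{-5/2}\|\vw\|_2+C\epsilon^\alpha[\nabla\vw]_\alpha .
\]
Choose $\epsilon=e^{-c\kappa t/5}$, with $c$ from Proposition \ref{prop:decay}. Propositions \ref{prop:decay} and \ref{prop:reg} then yield
\[
\|F(t)\|_\infty\le C\kappa^{n+1}(1+t)\,e^{-\alpha c\kappa t/5},\qquad t_1\le t<\tau .
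\]
Since $\kappa t_1=\kappa^\eta$, this part of the integral in \eqref{flux} decays faster than any power of $\kappa$. The claim is proved.

We now use \eqref{logrho}. The pressure is increasing, so $p(\max\vr)\ge\bar p\ge p(\min\vr)$. For almost every $t<\tau$ it follows that
\[
\nu\frac{\D}{\D t}\log\max\vr\le\|F\|_\infty,\qquad\nu\frac{\D}{\D t}\log\min\vr\ge-\|F\|_\infty .
\]
For large $\kappa$, \eqref{flux} implies $\frac2{3M}\le\vr\le\frac{3M}2$ on $[0,\tau)$. Hence $\tau=\lt$. If $\lt$ were finite, Propositions \ref{prop:decay} and \ref{prop:reg} would bound $\vw$ in $C^{1,\alpha}$ on $[\lt/2,\lt)$, contradicting \eqref{crit}. Therefore $\lt=\infty$.

The estimate for the velocity is Proposition \ref{prop:decay}. Finally, by \eqref{logrho}, the function $d=\log\max\vr-\log\min\vr$ satisfies
\[
\nu d'\le-\big(p(\max\vr)-p(\min\vr)\big)+2\|F\|_\infty\le-cd+2\|F\|_\infty .
\]
With \eqref{flux} this gives $d(t)\le Ce^{-ct}$, after decreasing $c$. Since mass is conserved, the estimate for the density follows.
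\end{proof}

\end{document}
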